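\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\gin}{g_{\mathrm{in}}}
\newcommand{\gout}{g_{\mathrm{out}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Part}[1]{\bigskip\begin{center}{\Large\textsc{#1}}\end{center}}
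\allowdisplaybreaks

\begin{document}

\title[Euler when inflow meets outflow]{The incompressible Euler equations\\ when inflow meets outflow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known theory of the incompressible Euler equations with the velocity prescribed at inflow keeps the inflow and outflow parts of the boundary apart, and so allows no flow through a ball. We establish local well-posedness, in two and three dimensions, when the two parts meet. The domain is any smooth bounded one, the data may be large, and the interface may move. We ask that the prescribed velocity cross the interface from the inflow side to the outflow side. The vorticity can become unbounded at the interface instantly, and the $C^{1/2}$ regularity that we obtain for the velocity is optimal. If the direction of crossing is reversed, existence in our class fails. Near a uniform flow through a uniformly convex domain, solutions are global and exponentially stable.
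\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\Part{Part I: Overview}

\section{Introduction}

Fix a smooth, bounded, connected domain $\Omega\subset\R^d$, $d\in\{2,3\}$, with boundary $\Gamma$ and outer unit normal $n$, and write $Q=(0,T)\times\Omega$. Given a divergence-free field $U$, set $g=U\cdot n$ and split $[0,T]\times\Gamma$ into
\[
\Gamma_+=\{g<0\},\qquad \Gamma_-=\{g>0\},\qquad \Sigma=\{g=0\}.
\]
Fluid enters through $\Gamma_+$ and leaves through $\Gamma_-$. We study the problem
\begin{equation}\label{e:Euler}
\begin{cases}
\partial_t u+u\cdot\nabla u+\nabla p=f,\quad \dv u=0&\text{in }Q,\\
u(0)=u_0&\text{in }\Omega,\\
u\cdot n=g&\text{on }[0,T]\times\Gamma,\\
u=U&\text{on }\Gamma_+.
\end{cases}
\end{equation}

Short-time solvability of \eqref{e:Euler} in $C^{1,\alpha}$ is proved in Chapter 4 of \cite{AKM}. Gie, Kelliher, and Mazzucato \cite{GKM} extended it to all higher H\"older classes and to multiply connected domains. That theory needs $g$ to stay away from zero on $\Gamma_+$. On a smooth boundary, inflow must then occupy whole components, so if $\Gamma$ is connected no fluid can pass through $\Omega$. A change of sign of $g$ is singled out in \cite{GKM} as a serious difficulty, and the same restriction is imposed in recent work on the vanishing viscosity limit \cite{MWW}.

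We allow $g$ to change sign, under the hypotheses
\begin{align}
\nabla_\Gamma g&\ne0\quad\text{on }\Sigma,\tag{H1}\label{H1}\\
\partial_tg+U\cdot\nabla_\Gamma g&>0\quad\text{on }\Sigma.\tag{H2}\label{H2}
\end{align}
The first says that the interface $\Sigma$ is regular. The second says that $U$ crosses it from $\Gamma_+$ to $\Gamma_-$. Both hold near a uniform flow through a ball. In any domain, and for any $g$ satisfying \eqref{H1}, condition \eqref{H2} holds for an open set of tangential data, which contains the large multiples of $\nabla_\Gamma g$.

\begin{theorem*}[Informal statement of the main result]
Under \eqref{H1} and \eqref{H2}, smooth compatible data give a unique solution of \eqref{e:Euler} for a short time. It is classical away from $\Sigma$ and is $C^{1/2}$ up to $\Sigma$. The exponent $1/2$ cannot be improved, and the sign in \eqref{H2} cannot be reversed.
\end{theorem*}

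\subsection*{What happens at the interface}
This subsection is heuristic. Since $v=u-U$ vanishes on $\Gamma_+$, the momentum equation reduces there to
\[
g\,\partial_nv=G:=f-\partial_tU-U\cdot\nabla U-\nabla p .
\]
Compatible data make $G$ vanish on $\Sigma$ at $t=0$, but nothing keeps it so. The incoming vorticity then has size $1/|g|$. Under \eqref{H2}, a particle that enters where $g=-r$ reaches a depth of order $r^2$, and leaves after a time of order $r$ with $v\approx Gr$. The singularity therefore stays on $\Sigma$, and $|\nabla v|\approx 1/r$.

This behavior is critical in two ways. The integral of $|\nabla u|$ along a trajectory is of order one at every scale $r$. Also, a general $C^{1/2}$ velocity just fails to give a bounded pressure gradient, while it is $\nabla p/g$ that generates the vorticity.

\subsection*{Function spaces}
Let $y\in C^\infty(\ol\Omega)$ be positive in $\Omega$, with $y=0$ and $|\nabla y|=1$ on $\Gamma$. On all of $\ol\Omega$ put
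\[
n=-\nabla y,\qquad P=I-n\otimes n,\qquad g=U\cdot n,\qquad \rho=y+g^2,\qquad r=\sqrt\rho .
\]
The weight $\rho$ vanishes exactly on $\Sigma$. Fix $\alpha\in(0,1/200]$. For $\sigma\ge0$, the space $X_\sigma$ has the norm
\[
\norm{\theta}_\sigma=\sup_x\rho^\sigma|\theta|+\sup_{x\ne x'}\min\{\rho(x),\rho(x')\}^{\sigma+\alpha}\,\frac{|\theta(x)-\theta(x')|}{|x-x'|^\alpha}.
\]
For functions of $(t,x)$ we also take the supremum over $t$. For a matrix field $M$, set
\[
\norm{M}_\M=\norm{M}_{1/2}+\norm{MP}_{1/8}+\norm{M^Tn}_{1/8}.
\]
Let $Y_T$ consist of the continuous, divergence-free fields $v$ on $\ol Q$ that are tangent to $\Gamma$ and satisfy
\[
\norm{v}_{Y_T}:=\norm{v}_{L^\infty(Q)}+\norm{\nabla v}_\M+\norm{\partial_tv}_{L^\infty L^2}<\infty .
\]
Thus only the normal derivative of the tangential velocity may be as large as $1/r$. The other entries of $\nabla v$ are $O(r^{-1/4})$. We write $Y_T^0$ for the subspace on which $v(0)=0$. These spaces do not depend on the choice of $y$.

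By a \emph{solution} we mean a field $u\in C(\ol Q)$ with $\nabla u\in L^\infty L^2$ that satisfies \eqref{e:Euler} in distributions for some $p$.

\subsection*{Compatibility conditions}
We assume that $U$ is smooth on $[0,T_0]\times\ol\Omega$, that $u_0$ is smooth and divergence-free with $u_0\cdot n=g(0)$ on $\Gamma$, and that $f\in C^{2\alpha}([0,T_0];C^k(\ol\Omega))$ for every $k$. Let
\[
\dot u_0=f(0)-u_0\cdot\nabla u_0-\nabla p^0,
\]
with $p^0$ chosen so that $\dv \dot u_0=0$ and $\dot u_0\cdot n=\partial_tg(0)$ on $\Gamma$. We call such data \emph{compatible} if
\[
u_0=U(0)\quad\text{and}\quad \dot u_0=\partial_tU(0)\qquad\text{on }\Gamma_+(0).
\]
These are the lowest-order conditions of \cite{AKM,GKM}. Nothing further is imposed on $\Sigma$.

\subsection*{Main results}

\begin{theorem}\label{T:local}
Let the data be compatible and satisfy \eqref{H1} and \eqref{H2}. For some $T>0$, problem \eqref{e:Euler} has exactly one solution with $u-U\in Y_T$. It belongs to $L^\infty(0,T;C^{1/2}(\ol\Omega))\cap C^1(\ol Q\setminus\Sigma)$, and $\nabla p\in C(\ol Q)$. Any Lipschitz solution on an interval $[0,T']\subset[0,T]$ coincides with $u$. Two such solutions with the same $U$ satisfy, on a possibly shorter interval,
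\[
\norm{u_1-u_2}_{L^\infty L^2}\le C\big(\norm{u_1(0)-u_2(0)}_{L^2}+\norm{f_1-f_2}_{L^2(Q)}\big).
\]
\end{theorem}

The next theorem shows that both the loss of regularity and the sign condition belong to the problem itself.

\begin{theorem}\label{T:sharp}
Let $\bar u$ be a smooth solution of the unforced Euler equations on $[0,T_0]\times\ol\Omega$, with $g=\bar u\cdot n$ satisfying \eqref{H1}. Let $z_0\in\Sigma(0)$, and let $W(x)$ be smooth, divergence-free and tangent to $\Gamma$, with $W(z_0)\ne0$. Take $u_0=\bar u(0)$ and any $\eps\ne0$.
\begin{enumerate}
\item[(i)] Suppose that $\bar u$ satisfies \eqref{H2}. Let $U=\bar u+\eps e^{-1/t}W$ and $f=0$. For every small $t>0$, the solution of Theorem~\ref{T:local} has unbounded vorticity, and $u(t)\notin C^\beta(\ol\Omega)$ for all $\beta>1/2$. In particular, there is no Lipschitz solution on any interval $[0,T]$.
\item[(ii)] Suppose that $\partial_tg+\bar u\cdot\nabla_\Gamma g<0$ at $(0,z_0)$. Let $U=\bar u$ and $f=\eps t^{2\alpha}W$. These data are compatible, but there is no solution with $u-U\in Y_T$ for any $T>0$.
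\end{enumerate}
\end{theorem}

The data in (i) are smooth and compatible to every order. A uniform flow satisfies the hypothesis of (i) in a ball, and that of (ii) on the inner boundary of a spherical shell.

\begin{theorem}\label{T:global}
Let $\Omega$ be convex with positive principal curvatures, and let $e\ne0$ be a constant vector. There are $k$ and $\eps_*,c,C>0$ with the following property. If compatible data on $[0,\infty)$ satisfy
\[
\eps:=\norm{u_0-e}_{C^k(\ol\Omega)}+\norm{U-e}_{C^k([0,\infty)\times\ol\Omega)}+\norm{f}_{C^k([0,\infty)\times\ol\Omega)}\le\eps_*,
\]
then the solution exists and is unique for all time, with $\sup_T\norm{u-U}_{Y_T}\le C\eps$. Two such solutions with the same $U$ satisfy
\[
\norm{(u_1-u_2)(t)}_{L^2}^2\le Ce^{-ct}\norm{(u_1-u_2)(0)}_{L^2}^2+C\int_0^te^{-c(t-s)}\norm{(f_1-f_2)(s)}_{L^2}^2\,ds .
\]
\end{theorem}

\begin{remark}
Our estimates use that $G$ is small on $\Sigma$, which compatibility guarantees for a short time. We do not treat continuation once $G$ is large, points where \eqref{H1} or \eqref{H2} degenerates (this includes impermeable walls), or the vanishing viscosity limit.
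\end{remark}

\subsection*{What is new in the approach}
The outer scheme comes from \cite{AKM}, in the form given in \cite{GKM}. One generates vorticity at inflow from a regularized pressure, applies Schauder's theorem, and recovers the tangential boundary condition afterward. Three further ingredients handle $\Sigma$.
\begin{itemize}
\item The singular part of $\nabla u$ is a shear $a\otimes n$ with $a\cdot n=0$. Its square vanishes, so the pressure is better than the size of $\nabla u$ suggests.
\item This structure is not visible in a weighted bound on the vorticity. We read it off from an auxiliary velocity, obtained by integrating a smoothed pressure gradient along trajectories. The true velocity differs from it by a less singular field.
\item Since $\nabla u\notin L^1_tL^\infty_x$, the usual uniqueness proof fails. We add an energy estimate with the weight $\phi=1-g/r$. This weight decreases at rate $1/r$ along the flow and vanishes on $\Gamma_-$, where the pressure loses a derivative. The same estimate gives the decay in Theorem~\ref{T:global}.
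\end{itemize}

\subsection*{Other prior work}
Petcu \cite{Petcu} treated \eqref{e:Euler} in a channel, and Temam and Wang \cite{TW} showed that it is the inviscid limit of flows with injection and suction. Other boundary conditions have also been studied. Yudovich \cite{Yud} prescribed the incoming vorticity in two dimensions. The normal velocity alone determines an analytic solution \cite{KOS}, but not a Gevrey one \cite{KOX}. The result closest to Theorem~\ref{T:global} is that of Guo and Wang \cite{GW}. They prove global stability of shear flows in square and circular pipes, using a weight that is monotone along the flow. There the vorticity is prescribed and $g$ does not vanish at inflow. For steady flows with prescribed Bernoulli function and normal vorticity, see \cite{Alber,Seth}.

Our weight $\rho$ is an analog of the kinetic distance used near grazing trajectories in \cite{GKTT}. The exponent $1/2$ is familiar from kinetic transport, as in \cite{AnLee}. The use of better tangential regularity to control a singular vorticity recalls Chemin's striated estimates \cite{Chemin}.

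\subsection*{Structure of the paper}
The rest of Part I constructs an operator $A$ and reduces Theorem~\ref{T:local} to a few propositions. Part II contains the estimates on trajectories and on the pressure. Part III proves the propositions and then Theorems~\ref{T:sharp} and~\ref{T:global}. The elliptic estimates are in Appendix~\ref{A:elliptic}.

\subsection*{Notation}
We use $(\nabla w)_{ij}=\partial_jw_i$ and $(a\otimes b)_{ij}=a_ib_j$, and we regard the vorticity as the matrix $\curl w=\nabla w-(\nabla w)^T$. We write $D=\partial_t+u\cdot\nabla$, $\gin=\max\{-g,0\}$ and $\gout=\max\{g,0\}$. The Leray projector onto divergence-free fields tangent to $\Gamma$ is $\PP$. Time slices are denoted $\Gamma_\pm(t)$ and $\Sigma(t)$, and norms on $\Gamma_+$ are space-time norms. We assume \eqref{H1} throughout, and \eqref{H2} unless we say otherwise.

\section{Normalizing the data}\label{S:normal}

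The compatibility conditions let us absorb the initial data into $U$.

\begin{lemma}\label{L:normal}
For compatible data there is a smooth, divergence-free field $V$, tangent to $\Gamma$ and zero on $\Gamma_+$, such that $U+V=u_0$ and $\partial_t(U+V)=\dot u_0$ at $t=0$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a cutoff equal to $1$ near $0$, with small support. The flow on $\Gamma$ of the field $-\zeta(g)\,\partial_tg\,\nabla_\Gamma g/|\nabla_\Gamma g|^2$ preserves $g$ near $\Sigma$, so it carries $\Gamma_+(0)$ onto $\Gamma_+(t)$.

Let $a$ be smooth, divergence-free, tangent to $\Gamma$ and zero on $\Gamma_+(0)$. Let $a_t$ be the pushforward of $a|_\Gamma$ by this flow. Define $\mathsf Ea(t)$ to be $a$ plus the solution of the Stokes system with boundary value $a_t-a|_\Gamma$. Then $\mathsf Ea$ vanishes on $\Gamma_+$ and $\mathsf Ea(0)=a$. Also $\partial_t\mathsf Ea(0)$ vanishes on the open set $\Gamma_+(0)$. With $a=u_0-U(0)$, take
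\[
V=\mathsf Ea+t\,\mathsf E\big(\dot u_0-\partial_tU(0)-\partial_t\mathsf Ea(0)\big),
\]
multiplied by a cutoff in $t$ that equals $1$ near $0$ and is supported in $[0,1]$.
\end{proof}

Replacing $U$ by $U+V$ does not change the boundary conditions or the hypotheses, because $\Sigma\subset\ol{\Gamma_+}$. It changes $g$ by $O(y)$, which gives a comparable weight $\rho$. We make this replacement and set
\[
F=\PP(f-\partial_tU-U\cdot\nabla U),\qquad [F]_T=\norm{F}_{C^\alpha(\ol Q)}+\sup_{t\le T}\norm{F(t)}_{C^{1,\alpha}(\ol\Omega)} .
\]
Now $F(0)=\PP\nabla p^0=0$, so $[F]_T\le CT^\alpha$. After a known function is absorbed into $p$, the problem for $v=u-U$ becomes
\begin{equation}\label{e:v}
\partial_tv+u\cdot\nabla v+v\cdot\nabla U+\nabla p=F,\qquad v\in Y_T^0,\qquad v=0\text{ on }\Gamma_+ .
\end{equation}
The differential equation can also be written
\begin{equation}\label{e:Lamb}
\partial_tv+(\curl v)u+\nabla\big(p+U\cdot v+\tfrac12|v|^2\big)=F-(\curl U)v .
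\end{equation}

\section{The linearized problem}

Throughout, $\eps_0\in(0,1]$ is a small constant, which we decrease finitely many times. Let $v\in Y_T^0$ with $\norm v_{Y_T}\le\eps_0$, and let $u=U+v$. We do not assume that $v$ vanishes on $\Gamma_+$.

Let $\eta(s)=\eta(s;t,x)$ be the trajectory of $u$ with $\eta(t)=x$. By Lemma~\ref{L:traj}, if $(t,x)\notin\Sigma$ it can be followed backward to an \emph{entry point} $\mu=(\tau,\eta(\tau))$, where either $\tau=0$ or $\mu\in\Gamma_+$. Given a source $\Xi$, we use Weber's formula
\begin{equation}\label{e:Weber}
\Theta(t,x)=\int_\tau^t\nabla\eta(s)^T\,\Xi(s,\eta(s))\,ds .
\end{equation}
Sources will be measured in the norm
\[
\norm R_*=\inf\big\{\norm{R_1}_{5/8}+|J|^{1/4}\norm{R_2}_{1/2}\big\},
\]
where the infimum is over all splittings $R=R_1+R_2$ with $R_2$ supported in a time interval $J$.

\begin{prop}\label{P:linear}
Let $\Xi=F'-\nabla q$, and let $S$ be a field with $S(0)=0$ and $S=P\Xi$ on $\Gamma_+$. Assume that $F',q,\nabla q,S$ are continuous on $\ol Q$, that $\nabla F',\nabla S$ are continuous off $\Sigma$, and that
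\[
E:=\norm S_{C^\alpha(\Gamma_+)}+\norm{\nabla S}_*+\norm{\curl\Xi}_*<\infty .
\]
Then $\tilde v=\PP\Theta$ lies in $Y_T^0$ and satisfies
\begin{gather}
\partial_t\tilde v=\PP\big(\Xi-(\curl\tilde v)u\big),\qquad \curl\tilde v=\frac{S\otimes n-n\otimes S}{g}\ \text{ on }\Gamma_+,\label{e:lineq}\\
\norm{\tilde v}_{Y_T}\le C\big(E+\norm{\PP\Xi}_{L^\infty L^2}+\norm{\tilde v}_{L^\infty L^2}\big).\label{e:linest}
\end{gather}
\end{prop}

The proof is in Section~\ref{S:linear}. The field $S$ plays no part in the definition of $\tilde v$, so we are free to choose a convenient extension of $P\Xi|_{\Gamma_+}$.

\section{The regularized pressure, and the operator $A$}

If $a$ and $w$ are divergence-free and $w$ is tangent to $\Gamma$, integration by parts gives
\begin{equation}\label{e:swap}
\int_\Omega(a\cdot\nabla w-w\cdot\nabla a)\cdot\nabla\varphi=\int_\Gamma(a\cdot n)\,w\cdot\nabla_\Gamma\varphi .
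\end{equation}
Hence, if $v\in Y_T$ satisfies the differential equation in \eqref{e:v}, its pressure obeys
\begin{equation}\label{e:p}
\int_\Omega\nabla p\cdot\nabla\varphi=-\int_\Omega(v\cdot\nabla v+2v\cdot\nabla U)\cdot\nabla\varphi+\int_\Gamma\big(v\cdot\nabla_\Gamma g+g\dv_\Gamma v\big)\varphi .
\end{equation}

\begin{definition}
For $v\in Y_T$, let $p_v$ be the mean-zero function that satisfies \eqref{e:p}, with $g\dv_\Gamma v$ replaced by $\gout\dv_\Gamma v$, for all mean-zero $\varphi\in H^1(\Omega)$. For $v\in Y_T^0$ with $\norm v_{Y_T}\le\eps_0$, let
\[
Av=\PP\Theta,\qquad\text{where }\Theta\text{ is given by \eqref{e:Weber} with }\ \Xi=F-(\curl U)v-\nabla p_v .
\]
\end{definition}

If $v$ solves \eqref{e:v}, then $p_v$ is its pressure. The regularization in \cite{AKM,GKM} would also discard $v\cdot\nabla_\Gamma g$ on $\Gamma_+$. We keep that term, since otherwise the Neumann data would jump across $\Sigma$.

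\section{Proof of well-posedness}

Theorem~\ref{T:local} rests on the five propositions of this section, which are proved in Part III.

\begin{prop}\label{P:invariant}
There are $T_1,C_1>0$ with the following property. Let $0\le t_0\le T\le t_0+T_1$, and let $v\in Y_T^0$ satisfy $\norm v_{Y_T}\le\eps_0$ and $Av=v$ on $[0,t_0]$. Then $Av\in Y_T^0$ and
\[
\norm{Av}_{Y_T}\le C_1\big([F]_T+\norm v_{Y_{t_0}}\big)+\tfrac12\norm v_{Y_T},
\]
where $\norm v_{Y_{t_0}}$ means $0$ if $t_0=0$.
\end{prop}

\begin{prop}\label{P:continuous}
If $v_j\to v$ uniformly, with $v_j\in Y_T^0$ and $\norm{v_j}_{Y_T}\le\eps_0$, then $Av_j(t)\to Av(t)$ in $L^2$ for each $t$.
\end{prop}

\begin{prop}\label{P:BC}
If $v\in Y_T^0$, $\norm v_{Y_T}\le\eps_0$ and $Av=v$, then $v$ solves \eqref{e:v}.
\end{prop}

\begin{prop}\label{P:stability}
There are $\kappa,c,C>0$ with the following property. Let $u_1,u_2$ solve \eqref{e:Euler} with the same $U$, not necessarily normalized, and with forces $f_1,f_2$. Suppose that
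\begin{equation}\label{e:class}
|\nabla U|+|\nabla u_1|+|\nabla u_2|\le\kappa/r+K
\end{equation}
for some $K\ge0$. Then there is a quantity $\mathcal E(t)$, comparable to $\norm{(u_1-u_2)(t)}_{L^2}^2$, such that
\[
\mathcal E'+c\,\mathcal E\le C_K\,\mathcal E+C\norm{\PP(f_1-f_2)}_{L^2}^2 .
\]
In the setting of Theorem~\ref{T:global}, $C_K=0$ when $K=0$.
\end{prop}

\begin{prop}\label{P:gradient}
Let $v$ solve \eqref{e:v}, with $N=\norm v_{Y_T}$ of any size, and let $G=P(F-\nabla p_v)$. Then $G\in C(\ol Q)$ and
\[
|\nabla v|\le C\norm G_{L^\infty(\Gamma_+)}\,r^{-1}+C_N\,r^{-1/4},
\]
where $C$ does not depend on $N$.
\end{prop}

\begin{cor}\label{C:fixed}
Let $\bar v\in Y^0_{t_0}$ be a fixed point of $A$; this is vacuous if $t_0=0$. Let $t_0<T\le t_0+T_1$ and $2C_1([F]_T+\norm{\bar v}_{Y_{t_0}})\le L\le\eps_0$. If the set
\[
\mathcal K=\{v\in Y_T^0:\ v=\bar v\text{ on }[0,t_0],\ \norm v_{Y_T}\le L\}
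\]
is nonempty, then it contains a fixed point of $A$.
\end{cor}

\begin{proof}
The set $\mathcal K$ is convex. It is compact in $C(\ol Q)$, by \eqref{e:interp} below and the lower semicontinuity of the norm. The restriction of $Av$ to $[0,t_0]$ depends only on that of $v$, so Proposition~\ref{P:invariant} gives $A\mathcal K\subset\mathcal K$. Proposition~\ref{P:continuous} and compactness make $A$ continuous on $\mathcal K$. Schauder's theorem applies.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:local}}]
Normalize the data. Since $[F]_T\to0$ as $T\to0$, we may apply Corollary~\ref{C:fixed} with $t_0=0$, $T$ small and $L=2C_1[F]_T$. By Proposition~\ref{P:BC}, the fixed point $v$ solves \eqref{e:v}. The stated regularity follows from \eqref{e:interp}, Proposition~\ref{P:pressure}(i) and the equation. Moreover $r|\nabla v|+|G|\le C[F]_T$, and we shrink $T$ until this is much smaller than $\kappa$.

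If $u'$ is a Lipschitz solution, or the solution just constructed from other data with the same $U$, then \eqref{e:class} holds for $u$ and $u'$ with some $K$. Proposition~\ref{P:stability} and Gr\"onwall's lemma give the last two assertions of the theorem.

Finally, let $v'\in Y_T^0$ be another solution of \eqref{e:v}, and let $[0,t_1]$ be the largest interval on which $v'=v$. Suppose that $t_1<T$. The field $G'$ associated with $v'$ is continuous and equals $G$ on $[0,t_1]$, so it stays small slightly beyond $t_1$. Since $C_Nr^{-1/4}\le\kappa/(4r)+K$ for some $K$, Proposition~\ref{P:gradient} gives \eqref{e:class} on this longer interval. Then $v'=v$ there by Proposition~\ref{P:stability}, a contradiction.
\end{proof}

\Part{Part II: Preliminary Estimates}

\section{Conventions and properties of the function spaces}

We work in one of two settings. In the \emph{local setting}, $T_0<\infty$, and constants may depend on $\Omega$, $U$, $T_0$ and $\alpha$. In the \emph{global setting} of Theorem~\ref{T:global}, $T_0=\infty$, $U$ is close to $e$ in $C^4$, and constants depend only on $\Omega$, $e$ and $\alpha$. In neither case do they depend on $T$. The propositions of Part I hold in both settings.

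In the global setting we choose $y$ with $\nabla^2y<0$ on $\ol\Omega$. For instance, take a regularized minimum of $\dist(\cdot,\Gamma)-\dist(\cdot,\Gamma)^2$ and a suitable function $a-b|x|^2$. In both settings,
\begin{equation}\label{e:H}
(\partial_t+U\cdot\nabla)g\ge c_0-C_0\rho\quad\text{on }\ol Q,\qquad c_0>0 .
\end{equation}
In the local setting this follows from \eqref{H2} and compactness. In the global setting the left side is close to $-e\cdot\nabla^2y\,e$, so we take $C_0=0$. There \eqref{H1} holds uniformly, because the curvatures are positive.

The function $\rho$ is Lipschitz, and $\rho\ge y\simeq\dist(\cdot,\Gamma)$. Hence in $\norm\cdot_\sigma$ it suffices to consider pairs with $|x-x'|\le c_1\rho(x)$, for any fixed small $c_1$. Clearly $X_\sigma X_{\sigma'}\subset X_{\sigma+\sigma'}$, the spaces increase with $\sigma$, and $C^\alpha\subset X_0$. For $0\le\sigma<1$ we have the elementary bounds
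\begin{equation}\label{e:HL}
\int_{B_\ell(x)\cap\Omega}y^{-\sigma}\lesssim \ell^{d-\sigma},\qquad |\nabla\theta|\le y^{-\sigma}\ \Longrightarrow\ |\theta(x)-\theta(x')|\lesssim|x-x'|^{1-\sigma}.
\end{equation}
Since $\int_\Gamma g=0$, \eqref{H1} implies that $\Gamma_+(t)$ is nonempty. It also gives
\begin{equation}\label{e:trans}
\dist(x,\Gamma_+(t))\lesssim y+\gout,\qquad \big|\Gamma\cap\{|g(t)|<\delta\}\big|\lesssim\delta,\qquad \int_\Omega\rho^{-s}\le C_s\quad(s<3/2).
\end{equation}
In particular $X_{5/8}\subset L^2$. A field $v\in Y_T$ is therefore bounded in $H^1(\Omega)\cap C^{1/2}(\ol\Omega)$, and its trace is bounded in $H^1(\Gamma)$. Interpolation gives
\begin{equation}\label{e:interp}
\norm w_{L^\infty}\lesssim\norm w_{L^2}^{1/4}\norm w_{C^{1/2}}^{3/4},\qquad \norm v_{C^{1/4}(\ol Q)}\lesssim\norm v_{Y_T}.
\end{equation}
By the H\"older bound on $\nabla v$, it follows that $\nabla v$ is continuous on $\ol Q\setminus\Sigma$.

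\begin{lemma}\label{L:algebra}
For matrix fields $M$ and $M'$,
\begin{gather*}
\norm{MM'}_{5/8}+\norm{M^TM'-M'^TM}_{5/8}\lesssim\norm M_\M\norm{M'}_\M,\\
\norm{\tr M}_{1/8}\lesssim\norm M_\M,\qquad |M|\lesssim|M-M^T|+\rho^{-1/8}\norm M_\M .
\end{gather*}
\end{lemma}

\begin{proof}
We have $M=MP+(Mn)\otimes n$, and so $MM'=(MP)M'+(Mn)\otimes(M'^Tn)$. Modulo $X_{5/8}$, the product $M^TM'$ equals $(Mn\cdot M'n)\,n\otimes n$, which is symmetric. Finally, $\tr M=\tr(MP)+n\cdot M^Tn$ and $Mn=(M-M^T)n+M^Tn$.
\end{proof}

\section{Flow map estimates}

Recall the weight $\phi=1-g/r$. It takes values in $[0,2]$ and vanishes on $\Gamma_-$.

\begin{lemma}\label{L:sweep}
There is $\kappa_0>0$ such that, if $u=U+v$ and
\begin{equation}\label{e:small}
|v|\le\kappa_0+Kr,\qquad|v\cdot n|\le\kappa_0\sqrt y+Ky,
\end{equation}
then off $\Sigma$ we have
\[
D\phi\le-c/r+C(C_0+K),\qquad|Dr|\le C(1+Kr).
\]
The second inequality does not use \eqref{H2}.
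\end{lemma}

\begin{proof}
We have $Dy=-g-v\cdot n$ and $D\rho=Dy+2gDg$, which give the second inequality. For the first, \eqref{e:H} yields
\begin{align*}
r^3D(g/r)&=yDg+\tfrac12g^2+\tfrac12g\,v\cdot n\\
&\ge y\big(c_0-C_0\rho-C\kappa_0-CKr\big)+\tfrac12g^2-\tfrac12|g|\big(\kappa_0\sqrt y+Ky\big).
\end{align*}
For small $\kappa_0$, this is at least $c\rho-C(C_0+K)r^3$.
\end{proof}

\begin{lemma}\label{L:traj}
Let $\norm v_{Y_T}\le\eps_0$ and $(t,x)\in\ol Q\setminus\Sigma$, and write $r=r(t,x)$. The backward trajectory has an entry point $\mu$, and
\[
\int_\tau^t\frac{ds}{r(s,\eta(s))}\le C,\qquad r(s,\eta(s))\simeq r,\qquad t-\tau\lesssim r,\qquad|\nabla\eta|\le C .
\]
Let primes refer to a second point $(t,x')$ with $\ell=|x-x'|\le c_1r^2$, labeled so that $\tau'\le\tau$. Then $|\eta-\eta'|\lesssim\ell$ on $[\tau,t]$, and $|\mu-\mu'|\lesssim\ell/r$.
\end{lemma}

\begin{proof}
For small $\eps_0$, \eqref{e:small} holds with $K=0$. Integrating the bound on $D\phi$ controls the integral of $1/r$, for as long as the trajectory stays in $\ol Q\setminus\Sigma$. Since $|D\log r|\le C/r$, the value of $r$ stays comparable to its value at time $t$. So the trajectory does not approach $\Sigma$, and $t-\tau\lesssim r$. It cannot leave backward through $\Gamma_-$, where $Dy<0$. Since $|\nabla u|\lesssim1/r$, Gr\"onwall's lemma bounds $\nabla\eta$. For small $c_1$, the same lemma and a continuity argument give $|\eta-\eta'|\lesssim\ell$ on $[\tau,t]$.

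It remains to bound $\tau-\tau'$ when $\tau>0$. In that case $g(\mu)=-r(\mu)\le-4cr$. So at time $\tau$ the second particle has $y\lesssim\ell$ and $g\le-3cr$. As $Dg$ is bounded, $g\le-2cr$ persists along $\eta'$ for a backward time $c'r$. During that time $y$ decreases backward, with $Dy\ge2cr-C\sqrt y\ge cr$. Hence $\tau-\tau'\le C\ell/r$, which is less than $c'r$ if $c_1$ is small.
\end{proof}

We say that $\theta$ has \emph{entry value} $\theta_0$ if $\theta(\mu)=\theta_0(\mu)$ when $\tau>0$, and $\theta(\mu)=0$ when $\tau=0$.

\begin{lemma}\label{L:transport}
Let $\norm v_{Y_T}\le\eps_0$, and let $\mathcal L$ be a field of linear maps with $\norm{\mathcal L}_{1/2}\le C$. Suppose that $D\theta=\mathcal L\theta+R$ along trajectories, with entry value $b/g$, where $b=0$ at $t=0$. Then
\[
\norm\theta_{1/2}\lesssim\norm b_{C^\alpha(\Gamma_+)}+\norm R_*,\qquad\text{and}\qquad\norm\theta_{1/8}\lesssim\norm R_*\quad\text{if }b=0 .
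\]
\end{lemma}

\begin{proof}
Take two points as in Lemma~\ref{L:traj}, and put $\xi=\ell/r^2$, so that $|\mu-\mu'|\lesssim\xi r$. Suppose that a number $a$ satisfies
\[
|\theta(\mu)|+\int_\tau^t|R(s,\eta)|\,ds\lesssim a,
\]
the same bound along $\eta'$, and
\[
|\theta(\mu)-\theta(\mu')|+\int_{\tau'}^\tau|R(s,\eta')|\,ds+\int_\tau^t|R(s,\eta)-R(s,\eta')|\,ds\lesssim\xi^\alpha a .
\]
Gr\"onwall's lemma gives $|\theta|\lesssim a$ on both trajectories. Hence
\[
\int_{\tau'}^\tau|\mathcal L\theta|(s,\eta')\,ds+\int_\tau^t|\mathcal L(s,\eta)-\mathcal L(s,\eta')|\,|\theta(s,\eta')|\,ds\lesssim\xi^\alpha a .
\]
A second application of Gr\"onwall's lemma gives $|\theta(t,x)-\theta(t,x')|\lesssim\xi^\alpha a$. By linearity it suffices to find $a$ in three cases.

If $R=0$, take $a=\norm b_{C^\alpha}/r$. When $\tau'>0$, use $|g(\mu)|\simeq r$, $|g(\mu)-g(\mu')|\lesssim\xi r$ and the H\"older bound on $b$. When $\tau'=0<\tau$, we have $\tau\lesssim\xi r$. By \eqref{e:trans}, $\mu$ is then within $C\xi r$ of $\{0\}\times\Gamma_+(0)$, where $b$ vanishes.

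If $b=0$ and $R=R_1$, take $a=\norm{R_1}_{5/8}\,\rho^{-1/8}$, using $t-\tau\lesssim r$ and $\tau-\tau'\lesssim\xi r$.

If $b=0$ and $R=R_2$ is supported in $J$, take $a=\norm{R_2}_{1/2}|J|^{1/4}\rho^{-1/8}$. Here we use
\[
\min\{r,|J|\}/r\le(|J|/r)^{1/4},\qquad\min\{\xi r,|J|\}/r\le\xi^{3/4}(|J|/r)^{1/4}.\qedhere
\]
\end{proof}

The next lemma is local, and needs neither smallness nor \eqref{H2}.

\begin{lemma}\label{L:Weber}
Let $v\in Y_T$ and $\Xi=F'-\nabla q$. Assume that $F'$, $q$, $S$ and their gradients are continuous off $\Sigma$. Work on the open set of points of $Q$ whose backward trajectory reaches $\{t=0\}$ or $\Gamma_+$ without meeting $\Sigma$. There $\Theta$ is continuous and satisfies, in distributions,
\begin{equation}\label{e:Cartan}
\partial_t\Theta+(\curl\Theta)u+\nabla(u\cdot\Theta)=\Xi .
\end{equation}
The distribution $\omega=\curl\Theta$ is the function that solves, along trajectories,
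\begin{equation}\label{e:omega}
D\omega+\omega\nabla u+(\nabla u)^T\omega=\curl\Xi,\qquad\text{with entry value }(\Xi\otimes n-n\otimes\Xi)/g .
\end{equation}
Also $m=\int_\tau^tS(s,\eta(s))\,ds$ is locally Lipschitz in $x$, and $M=\nabla m$ solves
\begin{equation}\label{e:M}
DM+M\nabla u=\nabla S,\qquad\text{with entry value }S\otimes n/g .
\end{equation}
\end{lemma}

\begin{proof}
Extend all fields slightly past $\ol Q$ near the trajectory, keeping their regularity. By the implicit function theorem, $\tau$ is locally Lipschitz. Differentiating $y(\eta(\tau))=0$ gives $\nabla\tau=-\nabla\eta(\tau)^Tn/g(\mu)$ where $\tau>0$. On $\{\tau=0\}$ we have $\nabla\tau=0$ almost everywhere. Hence
\begin{align*}
\nabla m&=\int_\tau^t\nabla S\,\nabla\eta\,ds+1_{\tau>0}\,\frac{S\otimes n}{g}(\mu)\,\nabla\eta(\tau),\\
\curl\Theta&=\int_\tau^t\nabla\eta^T(\curl\Xi)\nabla\eta\,ds+1_{\tau>0}\,\nabla\eta(\tau)^T\,\frac{\Xi\otimes n-n\otimes\Xi}{g}(\mu)\,\nabla\eta(\tau).
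\end{align*}
For the second formula, keep $\tau$ fixed and first let $\eta$, $F'$ and $q$ be smooth in $x$. The second derivatives of $\eta$ and $q$ cancel by symmetry. So the formula passes to limits in $C^1_x$.

These are Duhamel's formulas for \eqref{e:M} and \eqref{e:omega}. Likewise, \eqref{e:Weber} is Duhamel's formula for $D\Theta+(\nabla u)^T\Theta=\Xi$. As $u$ is $C^1$ in $x$ and $\Theta$ is continuous, this equation holds in distributions and can be rearranged into \eqref{e:Cartan}.
\end{proof}

\section{Pressure estimates}\label{S:pressure}

This section does not use \eqref{H2}.

\begin{prop}\label{P:pressure}
Let $v\in Y_T$ and $N=\norm v_{Y_T}$.
\begin{enumerate}
\item[(i)] $\norm{p_v(t)}_{C^{1,\alpha}}\lesssim N+N^2$, and $\nabla p_v\in C(\ol Q)$. If $v_j\to v$ uniformly with bounded $Y_T$ norms, then $\nabla p_{v_j}\to\nabla p_v$ uniformly.
\item[(ii)] There is a continuous field $\Pi=\Pi_1+\Pi_2$, equal to $\nabla p_v$ on $\Gamma_+$, with
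\[
\norm{\Pi_1}_0+\norm{\nabla\Pi_1}_{5/8}\lesssim N^2,\qquad\norm{\Pi_2}_0+\norm{\nabla\Pi_2}_{1/2}\lesssim N .
\]
At time $t$, $\Pi_1$ depends quadratically and $\Pi_2$ linearly on $v(t)$ alone.
\item[(iii)] $\norm{\nabla p_v}_{C^{1/60}(\Gamma_+)}\lesssim N+N^2$. If $N\le1$, then for every $\delta>0$,
\[
\norm{\nabla p_v}_{C^\alpha(\Gamma_+)}\le\delta N+C_\delta\norm v_{L^\infty L^2}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{(i)} Write $p_v=p_1+p_2+h$. Here $p_1$ is produced by the term $v\cdot\nabla v$, $h$ by the Neumann datum $\psi=\gout\dv_\Gamma v$, and $p_2$ by the remaining terms. Thus
\begin{align*}
\Delta p_1&=-\tr(\nabla v\nabla v),&\partial_np_1&=v\cdot(\nabla n\,v),\\
\Delta p_2&=-2\tr(\nabla U\nabla v)+|\Omega|^{-1}\textstyle\int_\Gamma v\cdot\nabla_\Gamma g,&\partial_np_2&=v\cdot P\nabla g-2n\cdot(\nabla U\,v).
\end{align*}
By Lemma~\ref{L:algebra}, $\Delta p_1\in X_{5/8}\subset L^2$. So both functions lie in $H^2$, and Lemma~\ref{L:divcurl} gives
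\begin{equation}\label{e:p12}
\norm{\nabla p_1}_{C^{3/8}}+\norm{\nabla^2p_1}_{5/8}\lesssim N^2,\qquad\norm{\nabla p_2}_{C^{1/2}}+\norm{\nabla^2p_2}_{1/2}\lesssim N .
\end{equation}
On $\Gamma$ we have $\rho=g^2$ and $\dv_\Gamma v=\tr(\nabla v\,P)$. Therefore
\begin{equation}\label{e:psi}
|\psi|\lesssim N\gout^{3/4},\qquad\norm\psi_{C^\alpha(\Gamma)}\lesssim N .
\end{equation}
For the second bound, use the $X_{1/8}$ norm when $|x-x'|\le c_1\rho(x)$, and use $|\psi|\lesssim N\rho^{3/8}$ otherwise. Schauder theory gives $\norm h_{C^{1,\alpha}}\lesssim N$.

Now let $t_j\to t$, and let $v_j\to v$ uniformly with bounded $Y_T$ norms. Then $\nabla v_j(t_j)\to\nabla v(t)$ off $\Sigma(t)$. By uniform integrability, $v_j(t_j)\to v(t)$ in $H^1(\Omega)$ and in $H^1(\Gamma)$. So each of $p_1,p_2,h$ converges in $H^1$, and hence in $C^1$. This gives both continuity statements.

\textbf{(ii)} Let $\lambda=y+\gin$. For $x'\in\Gamma_-(t)$ we have
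\begin{equation}\label{e:lambda}
|x-x'|\gtrsim\lambda(x),\qquad\gout(x')\lesssim\gout(x)+|x-x'| .
\end{equation}
Write $h=\int_\Gamma\mathcal N(\cdot,x')\psi(x')\,dx'$, where $\mathcal N$ is the Neumann function. Then \eqref{e:Green} and the first bound in \eqref{e:psi} give
\begin{equation}\label{e:h}
|\nabla^jh|\lesssim N(\gout+\lambda)^{3/4}\lambda^{1-j},\qquad j=2,3 .
\end{equation}
This bound degenerates on $\Gamma_-$, so we evaluate $\nabla h$ slightly inside the domain there. For a small fixed $\delta_0>0$, let
\[
\Phi(t,x)=x-\delta_0\,\gout^{3/2}\,n(x).
\]
This is a $C^{1,1/2}$ map into $\ol\Omega$, and it is the identity where $g\le0$. It satisfies
\[
\lambda\circ\Phi\gtrsim y+|g|^{3/2}\gtrsim\rho,\qquad\gout\circ\Phi\lesssim(\lambda\circ\Phi)^{2/3}.
\]
So \eqref{e:h} yields $|\nabla^jh|\circ\Phi\lesssim N\rho^{3/2-j}$ for $j=2,3$. It follows that
\begin{equation}\label{e:shift}
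\norm{(\nabla h)\circ\Phi}_0+\norm{\nabla((\nabla h)\circ\Phi)}_{1/2}\lesssim N .
\end{equation}
Take $\Pi_1=\nabla p_1$ and $\Pi_2=\nabla p_2+(\nabla h)\circ\Phi$.

\textbf{(iii)} Given $\zeta\in C^1(\ol\Omega)$ with mean zero, let $\varphi$ be the mean-zero solution of $-\Delta\varphi=\zeta$, $\partial_n\varphi=0$. Then $\norm\varphi_{C^2}\lesssim\norm\zeta_{C^1}$, and integration by parts gives
\[
\int_\Omega p_v\zeta=\int_\Omega\big(v\cdot\nabla^2\varphi\,v-2(v\cdot\nabla U)\cdot\nabla\varphi\big)+\int_{\Gamma_+(t)}\varphi\,v\cdot\nabla_\Gamma g-\int_\Gamma\gout\,v\cdot\nabla_\Gamma\varphi .
\]
No derivative falls on $v$. By \eqref{e:trans} and \eqref{e:interp},
\begin{equation}\label{e:weak}
\begin{split}
\Big|\int p_v(t)\zeta\Big|&\lesssim(1+N)\norm{v(t)}_{L^\infty}\norm\zeta_{C^1},\\
\Big|\int(p_v(t)-p_v(t'))\zeta\Big|&\lesssim(N+N^2)|t-t'|^{1/4}\norm\zeta_{C^1}.
\end{split}
\end{equation}

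Let $(t,x)$ and $(t',x')$ be points of $\Gamma_+$ at a small distance $s$, and let $\ell\ge4s$ be small. Let $B$ be the ball of radius $\ell/4$ centered at $x-\ell n(x)$. On a segment from $x$ or $x'$ to $B$, the distance to the starting point is $O(y)$. So $\gout\lesssim y$ there, at time $t$ or $t'$ respectively. By \eqref{e:p12} and \eqref{e:h}, $|\nabla^2p_v|\lesssim(N+N^2)y^{-5/8}$ on these segments.

Hence $\nabla p_v(t,x)$ and $\nabla p_v(t',x')$ differ by $O((N+N^2)\ell^{3/8})$ from smooth averages of $\nabla p_v(t)$ and $\nabla p_v(t')$ over $B$. We estimate these averages by \eqref{e:weak}, with $\zeta$ a derivative of the averaging kernel, so that $\norm\zeta_{C^1}\lesssim\ell^{-5}$. This gives
\begin{align*}
|\nabla p_v(t,x)-\nabla p_v(t',x')|&\lesssim(N+N^2)\big(\ell^{3/8}+\ell^{-5}s^{1/4}\big),\\
|\nabla p_v(t,x)|&\lesssim(1+N)\big(N\ell^{3/8}+\ell^{-5}\norm{v(t)}_{L^\infty}\big).
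\end{align*}
The choice $\ell=s^{1/22}$ in the first line gives the $C^{1/60}$ bound. The second line holds for all small $\ell$. With \eqref{e:interp}, it gives the last claim with $L^\infty(\Gamma_+)$ in place of $C^\alpha(\Gamma_+)$. Interpolation between $L^\infty$ and $C^{1/60}$ completes the proof.
\end{proof}

\Part{Part III: Estimates on the Operator $A$, and Stability}

\section{The linear estimate}\label{S:linear}

\begin{proof}[\textbf{Proof of Proposition~\ref{P:linear}}]
Let $m$ and $M=\nabla m$ be as in Lemma~\ref{L:Weber}. Note that $\norm{\nabla u}_\M\le C$.

\textbf{The auxiliary velocity is a shear.} Lemma~\ref{L:transport}, applied to \eqref{e:M}, gives $\norm M_{1/2}\lesssim E$. Next,
\begin{align*}
D(MP)&=(\nabla S)P-M(\nabla u\,P)+M\,DP,\\
D(M^Tn)&=-(\nabla u)^T(M^Tn)+(\nabla S)^Tn+M^TDn .
\end{align*}
Both quantities have entry value zero, since $Pn=0$ and $S\cdot n=0$ on $\Gamma_+$. The fields $DP$ and $Dn$ lie in $X_0$, and $\nabla u\,P\in X_{1/8}$. In the second equation we regard the first term as $\mathcal L\theta$. All remaining terms are $O(E)$ in $\norm\cdot_*$, so Lemma~\ref{L:transport} gives
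\[
\norm M_\M\lesssim E .
\]
As $m=0$ on $\Gamma_+(t)$, \eqref{e:HL} also gives $\norm{m(t)}_{C^{1/2}}\lesssim E$.

\textbf{It carries the singular vorticity.} Let $Z=\curl\Theta-(M-M^T)$. By \eqref{e:omega} and \eqref{e:M},
\[
DZ+Z\nabla u+(\nabla u)^TZ=\curl\Xi-\curl S-\big((\nabla u)^TM-M^T\nabla u\big).
\]
The entry value is zero, because $\Xi-S$ is parallel to $n$ on $\Gamma_+$. By Lemma~\ref{L:algebra}, the last term is $O(E)$ in $X_{5/8}$. Hence $\norm Z_{1/8}\lesssim E$.

\textbf{The remainder.} The field $\Theta$ is bounded, and $\curl\tilde v=\curl\Theta\in L^2$. So $\tilde v\in L^\infty L^2$ and $\tilde v(t)\in H^1$. The field $w=\tilde v-m$ satisfies
\[
\curl w=Z,\qquad\dv w=-\tr M,\qquad w\cdot n=-m\cdot n\ \text{ on }\Gamma .
\]
Moreover $\nabla(m\cdot n)=M^Tn+(\nabla n)^Tm$. All these data are $O(E)$ in $X_{1/8}$, so Lemma~\ref{L:divcurl} gives
\[
\norm w_{L^\infty}+\norm{\nabla w}_{1/8}\lesssim E+\norm{\tilde v}_{L^\infty L^2}.
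\]
This bounds $\tilde v=m+w$ in $L^\infty$, and $\nabla\tilde v$ in $\norm\cdot_\M$.

Applying $\PP$ to \eqref{e:Cartan} gives the first equation in \eqref{e:lineq}. Therefore $\norm{\partial_t\tilde v}_{L^2}\lesssim\norm{\PP\Xi}_{L^2}+E$, which completes \eqref{e:linest}. The second equation in \eqref{e:lineq} is the entry value in \eqref{e:omega}. Finally $\tilde v(0)=0$, since $|\Theta|\le Ct\norm\Xi_{L^\infty}$.
\end{proof}

\section{An invariant set, and continuity of $A$}

\begin{proof}[\textbf{Proof of Proposition~\ref{P:invariant}}]
Put $N=\norm v_{Y_T}$ and $N_0=\norm v_{Y_{t_0}}$. We apply Proposition~\ref{P:linear} with
\begin{equation}\label{e:S}
S=P\big(F-(\curl U)v-\Pi\big),
\end{equation}
where $\Pi$ comes from Proposition~\ref{P:pressure}(ii). We have $S(0)=0$, because $F(0)=v(0)=0$.

In $\nabla S$ and $\curl\Xi$, the terms that are linear in $v$ are bounded in $X_{1/2}$, by $CN_0$ on $[0,t_0]$ and by $CN$ on $[t_0,T]$. The quadratic terms are bounded in $X_{5/8}$ by $CN^2$. Hence
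\[
\norm{\nabla S}_*+\norm{\curl\Xi}_*\le C\big([F]_T+N_0+T_1^{1/4}N+N^2\big).
\]
By Proposition~\ref{P:pressure}(iii) and \eqref{e:interp}, for any $\delta>0$,
\begin{equation}\label{e:Sholder}
\norm S_{C^\alpha(\Gamma_+)}+\norm{\PP\Xi}_{L^\infty L^2}\le C[F]_T+\delta N+C_\delta\norm v_{L^\infty L^2}.
\end{equation}
Thus $Av\in Y_T^0$. Integrating in time from $t_0$, where $Av=v$, gives
\[
\norm v_{L^\infty L^2}\le CN_0+T_1N,\qquad\norm{Av}_{L^\infty L^2}\le CN_0+T_1\norm{Av}_{Y_T}.
\]
Insert these bounds into \eqref{e:linest}. Choosing $\eps_0$ and $\delta$ small, and then $T_1$ small, gives the result.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{P:continuous}}]
The gradients $\nabla v_j$ converge uniformly on compact subsets of $\ol Q\setminus\Sigma$. The sources $\Xi_j$ converge uniformly, by Proposition~\ref{P:pressure}(i). Fix $(t,x)\in Q$. Its backward trajectory under $u$ avoids $\Sigma$, and it meets $\Gamma$ at most at its entry point, transversally. So $\eta_j$, $\nabla\eta_j$ and $\tau_j$ converge, and $\Theta_j(t,x)\to\Theta(t,x)$. The fields $\Theta_j$ are uniformly bounded. Hence $\Theta_j(t)\to\Theta(t)$ in $L^2$, and we apply $\PP$.
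\end{proof}

\section{Recovering the inflow condition}

The argument follows the plan of \cite{AKM,GKM}. Here the weight $\gin$ degenerates, and \eqref{H2} supplies a dissipative term that makes up for it.

\begin{proof}[\textbf{Proof of Proposition~\ref{P:BC}}]
By \eqref{e:lineq}, $v$ satisfies \eqref{e:Lamb} for some mean-zero pressure $p$, which obeys \eqref{e:p}. So $q=p-p_v$ satisfies
\begin{equation}\label{e:q}
\int_\Omega\nabla q\cdot\nabla\varphi=-\int_\Gamma\gin(\dv_\Gamma v)\varphi\qquad\text{for all mean-zero }\varphi\in H^1(\Omega).
\end{equation}
As for $h$ in Section~\ref{S:pressure}, we have $\nabla q\in C(\ol Q)$. Thus \eqref{e:Lamb} holds pointwise up to $\Gamma_+$.

On $\Gamma_+$, \eqref{e:lineq} gives
\[
P(\curl v)P=0,\qquad P(\curl v)u=P\big(F-(\curl U)v-\nabla p_v\big).
\]
The tangential part of \eqref{e:Lamb} therefore reads
\begin{equation}\label{e:bdry}
\partial_tv+\nabla_\Gamma\big(U\cdot v+\tfrac12|v|^2\big)+\nabla_\Gamma q=0\quad\text{on }\Gamma_+ .
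\end{equation}
Since $P(\nabla v)P$ is symmetric and $n\cdot(\nabla v\,v)=-v\cdot(\nabla n\,v)$, we have there
\[
v\cdot\nabla_\Gamma\big(U\cdot v+\tfrac12|v|^2\big)=v\cdot(\nabla U\,v)+u\cdot(\nabla v\,v)=\tfrac12(Pu)\cdot\nabla_\Gamma|v|^2+O(|v|^2).
\]
Next, $|v|+\gin|\dv_\Gamma v|\le C\eps_0$ on $\Gamma$. So \eqref{e:H} gives, for small $\eps_0$,
\[
\partial_t\gin+\dv_\Gamma(\gin Pu)\le-\tfrac12c_0+C\gin\quad\text{on }\Gamma_+ .
\]
Multiply \eqref{e:bdry} by $\gin v$ and integrate over $\Gamma$. We obtain
\[
\frac12\frac d{dt}\int_\Gamma\gin|v|^2+\frac{c_0}4\int_{\Gamma_+(t)}|v|^2+\int_\Gamma\gin\,v\cdot\nabla_\Gamma q\le C\int_\Gamma\gin|v|^2 .
\]
By \eqref{e:q} with $\varphi=q$, and the trace embedding $H^1(\Omega)\subset L^4(\Gamma)$,
\[
\int_\Gamma\gin\,v\cdot\nabla_\Gamma q=\norm{\nabla q}_{L^2}^2+\int_{\Gamma_+(t)}q\,v\cdot\nabla_\Gamma g\ge-C\norm v_{L^{4/3}(\Gamma_+(t))}^2 .
\]
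Splitting $\Gamma_+(t)$ at $\gin=\delta$ and using \eqref{e:trans},
\[
\norm v_{L^{4/3}(\Gamma_+(t))}^2\le C\delta^{1/2}\int_{\Gamma_+(t)}|v|^2+\frac C\delta\int_\Gamma\gin|v|^2 .
\]
For small $\delta$ the first term is absorbed. Since $v(0)=0$, Gr\"onwall's lemma gives $v=0$ on $\Gamma_+$.
\end{proof}

\section{Stability and uniqueness}

\begin{proof}[\textbf{Proof of Proposition~\ref{P:stability}}]
Let $w=u_1-u_2$ and $f=\PP(f_1-f_2)$, and take $D=\partial_t+u_1\cdot\nabla$. Then
\begin{equation}\label{e:w}
Dw+w\cdot\nabla u_2+\nabla\pi=f,\qquad w\cdot n=0\text{ on }\Gamma,\qquad w=0\text{ on }\Gamma_+ ,
\end{equation}
with $\partial_tw$ and $\nabla\pi$ in $L^\infty L^2$. Write $\norm\cdot$ for the $L^2(\Omega)$ norm, and set
\[
\mathcal I=\int_\Omega\frac{|w|^2}r,\qquad\mathcal B=\int_\Gamma\gout|w|^2 .
\]
The energy identity and \eqref{e:class} give
\begin{equation}\label{e:energy}
\frac d{dt}\norm w^2+\mathcal B\le2\kappa\,\mathcal I+2K\norm w^2+2\norm f\norm w .
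\end{equation}

\textbf{The weighted estimate.} The field $u_1-U$ vanishes on $\Gamma_+$ and is tangent to $\Gamma$. By \eqref{e:class}, \eqref{e:HL} and \eqref{e:trans}, it satisfies \eqref{e:small} with $CK$ in place of $K$, provided that $\kappa$ is small. We multiply \eqref{e:w} by $\phi w$. This is legitimate because $w\in H^1(Q)\cap L^\infty$ and $|\nabla_{t,x}\phi|\lesssim1/\rho\in L^1$. There is no boundary term, since $\phi=0$ on $\Gamma_-$ and $w=0$ on $\Gamma_+$. Lemma~\ref{L:sweep} and Young's inequality give
\begin{equation}\label{e:Morawetz}
\frac d{dt}\int_\Omega\phi|w|^2+\frac c2\,\mathcal I\le4\kappa\,\mathcal I+C(C_0+K)\norm w^2+4\norm f\norm w+C\int_\Omega r\phi^2|\nabla\pi|^2 .
\end{equation}

\textbf{The pressure.} By \eqref{e:swap},
\[
\nabla\pi=-(I-\PP)\big(w\cdot\nabla(u_1+u_2)\big)+\nabla h,\qquad h(x)=-\int_\Gamma\gout\,w\cdot\nabla_{x'}\mathcal N(x,x')\,dx' .
\]
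By Lemma~\ref{L:A2}, the first part contributes at most $C\kappa^2\mathcal I+CK^2\norm w^2$ to the last integral in \eqref{e:Morawetz}. We claim that
\begin{equation}\label{e:claim}
\int_\Omega r\phi^2|\nabla h|^2\lesssim\mathcal B .
\end{equation}
By \eqref{e:Green}, \eqref{e:lambda} and the Cauchy--Schwarz inequality,
\[
|\nabla h(x)|^2\lesssim\frac1{\lambda(x)}\int_{\Gamma_-(t)}\frac{g(x')^2|w(x')|^2}{|x-x'|^d}\,dx' .
\]
Where $g\ge0$ we have $\lambda=y$ and $\phi=y/(r(r+g))\le y/\rho$. Where $g<0$ we have $\lambda\gtrsim\rho$ and $\phi\le2$. In both cases $r\phi^2/\lambda\lesssim\phi/r$. So \eqref{e:claim} follows once we show that
\[
\int_\Omega\frac{\phi(x)\,dx}{r(x)|x-x'|^d}\lesssim\frac1{g(x')}\qquad\text{for }x'\in\Gamma_-(t).
\]
Write $\gamma=g(x')$. On $\{|x-x'|\le c\gamma^2\}$ we have $g>0$, $r\simeq\gamma$ and $\phi\lesssim|x-x'|/\gamma^2$. This region contributes $O(1/\gamma)$. A dyadic shell $|x-x'|\simeq\ell\ge c\gamma^2$ contributes $O(\ell^{-1/2})$, by \eqref{e:HL}. These terms also sum to $O(1/\gamma)$, which proves \eqref{e:claim}.

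\textbf{Conclusion.} Let $\mathcal E=\Lambda\norm w^2+\int\phi|w|^2$. Add $\Lambda$ times \eqref{e:energy} to \eqref{e:Morawetz}. Choose $\Lambda\ge1$ large enough to absorb $\mathcal B$, and then choose $\kappa$ small. Since $\norm w^2\lesssim\mathcal I$, we obtain the stated inequality with $C_K=C(C_0+K+K^2)$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{P:gradient}}]
Continuity of $G$ follows from Proposition~\ref{P:pressure}(i). Equation \eqref{e:v} can be written
\[
Dv+(\nabla u)^Tv=F-(\curl U)v-\nabla\big(p_v-\tfrac12|v|^2\big),
\]
and $v$ has entry value zero. So $v$ is given by \eqref{e:Weber} with this source. Lemmas~\ref{L:Weber} and~\ref{L:algebra} show that, along any trajectory that has an entry point,
\begin{equation}\label{e:Dcurl}
|D\curl v|\le C_N\,r^{-5/4},\qquad\text{with entry value }(G\otimes n-n\otimes G)/g .
\end{equation}
Also $v\cdot n$ vanishes on $\Gamma$ and has its gradient in $X_{1/8}$, while $v$ vanishes on $\Gamma_+$. So \eqref{e:HL} and \eqref{e:trans} give
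\begin{equation}\label{e:vn}
|v\cdot n|\le C_N\,y^{7/8},\qquad|v|\le C_N\,r^{1/2}.
\end{equation}
Neither \eqref{e:Dcurl} nor \eqref{e:vn} uses \eqref{H2}.

By \eqref{e:vn}, condition \eqref{e:small} holds with some $K$ depending on $N$. Lemma~\ref{L:sweep} then provides $r_N>0$ such that $D\phi\le-c/(2r)$ and $|Dr|\le2C$ on $\{r\le r_N\}$. We now argue as in Lemma~\ref{L:traj}. A backward trajectory that starts with $r\le r_N/C'$ has an entry point, lasts a time $O(r)$, and changes $r$ by at most a factor $C'$. These constants do not depend on $N$. Integrating \eqref{e:Dcurl} gives the asserted bound for $\curl v$ at such points, and it is trivial elsewhere. The last inequality of Lemma~\ref{L:algebra} transfers it to $\nabla v$.
\end{proof}

\section{Optimality}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:sharp}}]
In both parts the data are already normalized. If $v$ solves \eqref{e:v} and $N=\norm v_{Y_t}$, then $p_v(0)=0$. So Proposition~\ref{P:pressure}(iii) and \eqref{e:trans} give
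\begin{equation}\label{e:psmall}
|\nabla p_v(t)|\lesssim(N+N^2)\,t^{1/60}\quad\text{on }\ol{\Gamma_+(t)} .
\end{equation}

\textbf{(i)} Let $\chi(t)=\eps e^{-1/t}$. Hypothesis \eqref{H2} holds for $U$ on a short interval, and
\[
F=-\chi'W-\chi\,\PP\big(\bar u\cdot\nabla W+W\cdot\nabla\bar u+\chi W\cdot\nabla W\big).
\]
For small $t$ we have, on $[0,t]$, $\norm F_{C^2(\ol\Omega)}\lesssim|\chi'(t)|$ and $|\partial_tF|\lesssim t^{-2}|\chi'(t)|$. Hence $[F]_t\lesssim t^{-2\alpha}|\chi'(t)|$. Proposition~\ref{P:invariant} gives $\norm v_{Y_t}\le2C_1[F]_t$. Since $2\alpha<1/60$, \eqref{e:psmall} shows that
\[
F-\nabla p_v=-\chi'(t)\big(W+o(1)\big)\quad\text{on }\ol{\Gamma_+(t)},\quad\text{as }t\to0 .
\]
For each small $t>0$ we can therefore pick $z\in\Sigma(t)$ near $z_0$ with $G(t,z)\ne0$. By \eqref{e:lineq}, $\curl v(t)$ is unbounded near $z$.

Now let $x=z-sn(z)$ with $s\to0$, so that $y\simeq s$ and $r\simeq\sqrt s$. By Lemma~\ref{L:traj}, $t-\tau\lesssim\sqrt s$, so $\tau>0$. Along the trajectory $|Dy|\lesssim\sqrt s$, so $t-\tau\gtrsim\sqrt s$ as well. The field $Dv=F-\nabla p_v-v\cdot\nabla U$ is continuous on $\ol Q$ and nonzero at $(t,z)$. As $v(\mu)=0$, we conclude that $|v(t,x)|\simeq\sqrt s$, while $v(t,z)=0$. Thus $u(t)\notin C^\beta$ for $\beta>1/2$. By Theorem~\ref{T:local}, there is no Lipschitz solution.

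\textbf{(ii)} Here $F=\eps t^{2\alpha}W$. Suppose that $v$ solves \eqref{e:v}, and let constants depend on its norm. Since $v$ is continuous and $v(0)=0$, we have $Dg\le-c$ near $(0,z_0)$, for some $c\in(0,1]$. By \eqref{e:psmall}, there is a point $(t_1,z_1)\in\Sigma$ in this neighborhood, with $0<t_1<T$ and $G(t_1,z_1)\ne0$.

Take $x_j\in\Gamma_+(t_1)$ with $x_j\to z_1$, and put $\delta_j=|g(t_1,x_j)|$. Follow the trajectory from $(t_1,x_j)$ forward for a time $s\le s_0$, where $s_0$ is small and independent of $j$. By \eqref{e:vn} and the second inequality of Lemma~\ref{L:sweep}, $|Dr|\le C$. So along the trajectory
\[
g\le-\delta_j-cs,\qquad r\simeq\delta_j+s,\qquad Dy\ge\delta_j+cs-C(\delta_j+s)^{7/4}\ge cs/2 .
\]
The trajectory therefore stays in $\Omega$ and reaches $\{y\ge cs_0^2/4\}$. By \eqref{e:Dcurl}, $|\curl v|$ starts at a value comparable to $\delta_j^{-1}$ and changes by at most
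\[
C\int_0^{s_0}(\delta_j+s)^{-5/4}\,ds\lesssim\delta_j^{-1/4}.
\]
Hence $\curl v$ is unbounded on $\{y\ge cs_0^2/4\}$. This contradicts $v\in Y_T$.
\end{proof}

\section{Global solutions}

We now work in the global setting. For $k$ large, the field $V$ of Lemma~\ref{L:normal} is $O(\eps)$ in $C^4$. So the normalized data satisfy $\norm{U-e}_{C^4}+\sup_T[F]_T\le C\eps$.

\begin{prop}\label{P:apriori}
If $\eps_*$ and $\eps_0$ are small, then every fixed point $v\in Y_T^0$ of $A$ with $\norm v_{Y_T}\le\eps_0$ satisfies $\norm v_{Y_T}\le C_2[F]_T$, where $C_2$ does not depend on $T$.
\end{prop}

\begin{proof}
Let $N=\norm v_{Y_T}$. By Proposition~\ref{P:BC}, $v$ solves \eqref{e:v}. Apply Proposition~\ref{P:stability} to $u_1=u$ and $u_2=U$, with $K=0$. Here $\PP(f_1-f_2)=F$, and so
\begin{equation}\label{e:L2}
\norm v_{L^\infty L^2}\lesssim[F]_T .
\end{equation}

We next improve the bound on $\Pi_2$. Since $v=0$ on $\Gamma_+$, we can move the Neumann datum $v\cdot\nabla_\Gamma g$ from $p_2$ to $h$. The new $p_2$ satisfies \eqref{e:p12} with $\eps N$ in place of $N$. The new $h$ has Neumann datum $\psi=\dv_\Gamma(\gout v)$.

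Integrating $|\nabla_\Gamma v|\lesssim N|g|^{-1/4}$ from $\Sigma$, along gradient lines of $g$, gives $|v|\lesssim N\gout^{3/4}$ on $\Gamma$. So \eqref{e:psi}, \eqref{e:h} and \eqref{e:shift} hold for the new $h$. Integration by parts on $\Gamma$ also gives
\[
|\nabla^jh|\lesssim\norm v_{L^\infty}\lambda^{1-d-j},\qquad j=1,2,3 .
\]
We use this where $\rho\ge\delta/2$, recalling that $\lambda\circ\Phi\gtrsim\rho$. Where $\rho\le\delta$ we use \eqref{e:shift}. The result is
\[
\norm{\Pi_2}_{5/8}+\norm{\nabla\Pi_2}_{5/8}\le C(\eps+\delta^{1/8})N+C_\delta\norm v_{L^\infty(Q)} .
\]
We still have $\Pi=\nabla p_v$ on $\Gamma_+$, so we may define $S$ by \eqref{e:S} with this $\Pi$. The terms that contain $\curl U$ are $O(\eps N)$ in $X_{1/2}$. Now \eqref{e:linest}, \eqref{e:Sholder} and \eqref{e:interp} yield
\[
N\le C[F]_T+C\big(N+\eps+\delta^{1/8}\big)N+C_\delta\norm v_{L^\infty L^2}.
\]
Choose $\eps_0$, $\eps_*$ and $\delta$ small, and use \eqref{e:L2}.
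\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:global}}]
Let $t_j=(j+1)T_1/2$ for $j\ge1$. We construct fixed points $v^j\in Y_{t_j}^0$ of $A$ with $\norm{v^j}_{Y_{t_j}}\le C_2[F]_{t_j}$. Corollary~\ref{C:fixed} and Proposition~\ref{P:apriori} give $v^1$.

Given $v^j$, apply Corollary~\ref{C:fixed} with $t_0=t_j-T_1/2$, $T=t_{j+1}$, $\bar v=v^j|_{[0,t_0]}$ and $L=\eps_0$. Its hypothesis on $L$ holds if $\eps_*$ is small, independently of $j$. The set $\mathcal K$ is nonempty, because it contains $v^j$ multiplied by a time cutoff that equals $1$ on $[0,t_0]$ and vanishes near $t_j$. We obtain a fixed point $v^{j+1}$, and Proposition~\ref{P:apriori} restores the bound.

Since $v^{j+1}=v^j$ on $[0,t_j-T_1/2]$, these fields define a global solution with norm $O(\eps)$. For this solution $r|\nabla v|+|G|\le C\eps$, so uniqueness follows as in the proof of Theorem~\ref{T:local}. Finally, two such solutions satisfy \eqref{e:class} with $K=0$ for the original $U$. Proposition~\ref{P:stability} gives the decay estimate.
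\end{proof}

\appendix

\section{Elliptic estimates}\label{A:elliptic}

We use the following classical facts for smooth bounded domains. Let $\mathcal N$ be the Neumann function of $-\Delta$. Let $\mathcal G$ be the Green's matrix of $1-\Delta$ on vector fields, with the boundary conditions $w\cdot n=0$ and $(\curl w)n=0$. By \cite{Sol},
\begin{equation}\label{e:Green}
|\nabla_x^j\nabla_{x'}^k\mathcal N|+|\nabla_x^j\nabla_{x'}^k\mathcal G|\le C_{jk}|x-x'|^{2-d-j-k},\qquad j+k\ge1 .
\end{equation}
A field in $L^2$ with divergence and curl in $L^2$, and with zero normal trace, lies in $H^1$ \cite[Appendix I]{Temam}. For $w\in H^1$, whenever the right side is finite,
\begin{equation}\label{e:Schauder}
\norm w_{C^{1,\alpha}}\lesssim\norm{\dv w}_{C^\alpha}+\norm{\curl w}_{C^\alpha}+\norm{w\cdot n}_{C^{1,\alpha}(\Gamma)}+\norm w_{L^2};
\end{equation}
see \cite{ADN,BvW}. A mean-zero function with bounded Laplacian and $C^\alpha$ Neumann data lies in $C^{1,\alpha}(\ol\Omega)$, with the corresponding estimate.

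\begin{lemma}\label{L:divcurl}
Let $\sigma\in\{1/8,1/2,5/8\}$. Let $w\in H^1(\Omega)$ satisfy $w\cdot n=\beta$ on $\Gamma$, where $\beta$ is defined on $\ol\Omega$. Then
\[
\norm w_{C^{1-\sigma}}+\norm{\nabla w}_\sigma\lesssim\norm{\dv w}_\sigma+\norm{\curl w}_\sigma+\norm{\nabla\beta}_\sigma+\norm\beta_{L^\infty}+\norm w_{L^2}.
\]
\end{lemma}

\begin{proof}
Subtracting $\beta n$, we may assume that $\beta=0$. We may also assume that the right side equals $1$. Pair $w$ with $\mathcal G$ in the form $\int(\frac12\curl w:\curl\varphi+\dv w\dv\varphi+w\cdot\varphi)$. This expresses $w$ as $\int\mathcal Gw$ plus integrals of $\nabla_{x'}\mathcal G$ against $\dv w$ and $\curl w$, both of which are $O(y^{-\sigma})$.

By \eqref{e:Green} and \eqref{e:HL}, the latter integrals are bounded, and their increments over a distance $\ell$ are at most
\[
C\sum_{2^{-j}\le\ell}2^{-j(1-\sigma)}+C\ell\sum_{\ell<2^{-j}\lesssim1}2^{j\sigma}\lesssim\ell^{1-\sigma}.
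\]
The operator with kernel $\mathcal G$ maps $L^2$ into $L^\infty$, and $L^\infty$ into Lipschitz functions. Hence $\norm w_{C^{1-\sigma}}\lesssim1$.

Now fix $x$, let $\ell=c\rho(x)$, and let $\zeta$ be a standard cutoff on $B_\ell(x)$. Put $\tilde w=\zeta\,(w-w(x))$. Its divergence and curl are $O(\ell^{-\sigma-\alpha})$ in $C^\alpha$. On $\Gamma$ we have $\tilde w\cdot n=-\zeta\,w(x)\cdot n$. The smooth function $w(x)\cdot n$ equals $(w(x)-w)\cdot n$ on $\Gamma$, so it is $O(\ell^{1-\sigma})$ on the support of $\zeta$. Thus $\tilde w\cdot n$ is $O(\ell^{-\sigma-\alpha})$ in $C^{1,\alpha}(\Gamma)$.

By \eqref{e:Schauder}, $\norm{\nabla\tilde w}_{C^\alpha}\lesssim\ell^{-\sigma-\alpha}$. As $\tilde w$ is supported in $B_\ell(x)$, also $|\nabla\tilde w|\lesssim\ell^{-\sigma}$. These are the required bounds on $\nabla w$ near $x$.
\end{proof}

\begin{lemma}\label{L:A2}
Uniformly in $t$, we have $\int_\Omega r|(I-\PP)w|^2\lesssim\int_\Omega r|w|^2$.
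\end{lemma}

\begin{proof}
The operator $I-\PP$ is bounded on $L^2$, and off the diagonal it has the kernel $\nabla_x\nabla_{x'}\mathcal N$. By \eqref{e:Green}, it is a Calder\'on--Zygmund operator on $\Omega$. It is therefore bounded on $L^2$ with any Muckenhoupt $A_2$ weight; see \cite{CF}, and \cite{Fro} for this operator. The averages of $r$ and $1/r$ over $B_\ell(x)\cap\Omega$ are at most $C(\ell+\rho(x))^{1/2}$ and $C(\ell+\rho(x))^{-1/2}$. This is clear for $\ell\le c\rho(x)$, and follows from \eqref{e:HL} otherwise. So $r$ is an $A_2$ weight, uniformly in $t$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis, and L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. 17 (1964).

\bibitem{Alber} H. D. Alber, \emph{Existence of threedimensional, steady, inviscid, incompressible flows with nonvanishing vorticity}, Math. Ann. 292 (1992), 493--528.

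\bibitem{AnLee} G. An and D. Lee, \emph{Optimal $C^{1/2}$ regularity of the Boltzmann equation in non-convex domains}, arXiv:2507.07353.

\bibitem{AKM} S. N. Antontsev, A. V. Kazhikhov, and V. N. Monakhov, \emph{Boundary Value Problems in Mechanics of Nonhomogeneous Fluids}, North-Holland, 1990.

\bibitem{BvW} J. Bolik and W. von Wahl, \emph{Estimating $\nabla u$ in terms of $\dv u$, $\curl u$, either $(\nu,u)$ or $\nu\times u$ and the topology}, Math. Methods Appl. Sci. 20 (1997).

\bibitem{Chemin} J.-Y. Chemin, \emph{Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993).

\bibitem{CF} R. R. Coifman and C. Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. 51 (1974).

\bibitem{Fro} A. Fr\"ohlich, \emph{The Helmholtz decomposition of weighted $L^q$-spaces for Muckenhoupt weights}, Ann. Univ. Ferrara 46 (2000).

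\bibitem{GKM} G.-M. Gie, J. P. Kelliher, and A. L. Mazzucato, \emph{The 3D Euler equations with inflow, outflow and vorticity boundary conditions}, arXiv preprint, 2022.

\bibitem{GKTT} Y. Guo, C. Kim, D. Tonon, and A. Trescases, \emph{Regularity of the Boltzmann equation in convex domains}, Invent. Math. 207 (2017).

\bibitem{GW} Y. Guo and Y. Wang, \emph{Stability of inflow problem for hyperbolic systems}, arXiv:2604.17334.

\bibitem{KOS} I. Kukavica, W. O\.za\'nski, and M. Sammartino, \emph{The inviscid inflow-outflow problem via analyticity}, arXiv:2310.20439.

\bibitem{KOX} I. Kukavica, W. O\.za\'nski, and Q. Xu, \emph{Gevrey instability in the inviscid inflow-outflow problem}, arXiv:2607.04604.

\bibitem{MWW} A. L. Mazzucato, D. Wang, and W. Wei, \emph{On the vanishing viscosity limit for incompressible flows with inflow/outflow boundary conditions}, arXiv:2510.01101.

\bibitem{Petcu} M. Petcu, \emph{Euler equation in a 3D channel with a noncharacteristic boundary}, Differential Integral Equations 19 (2006).

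\bibitem{Seth} D. S. Seth, \emph{Steady three-dimensional ideal flows with nonvanishing vorticity in domains with edges}, arXiv:2006.10397.

\bibitem{Sol} V. A. Solonnikov, \emph{On Green's matrices for elliptic boundary value problems I, II}, Trudy Mat. Inst. Steklov. 110 (1970) and 116 (1971).

\bibitem{Temam} R. Temam, \emph{Navier--Stokes Equations: Theory and Numerical Analysis}, North-Holland, 1979.

\bibitem{TW} R. Temam and X. Wang, \emph{Boundary layers associated with incompressible Navier--Stokes equations: the noncharacteristic boundary case}, J. Differential Equations 179 (2002).

\bibitem{Yud} V. I. Yudovich, \emph{A two-dimensional non-stationary problem on the flow of an ideal incompressible fluid through a given region}, Mat. Sb. 64 (1964).

\end{thebibliography}

\end{document}
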